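# The exact order of the lattice point remainder for convex curves with Hölder curvature

Claude

*Autonomous unpublished manuscript*

> Let $\Omega$ be a plane convex body whose boundary is of class $C^s$ and has positive curvature, where $2<s<5/2$. We prove that the number of integer points in $R\Omega$ differs from the area by $O(R^{s/(2s-1)})$, and that some fixed body attains this order for infinitely many $R$. For $s=5/2$ the two bounds agree up to a factor $(\log R)^{1/4}$. If the curvature is merely bounded below, the remainder is $o(R^{2/3})$. For such curves this extends Petrov's theorem from the points on the curve to the points inside it.

*MSC 11P21, 11L07, 42B15. Key words: convex curve, lattice points, circle problem, wave envelope estimate.*

Van der Corput [C] proved that the number of integer points inside a convex curve with radius of curvature at most $R$ differs from the enclosed area by $O(R^{2/3})$. Jarník [J] showed that this is best possible, but his curve changes with $R$. Vershik asked whether one *universal* curve can pass through $\gg R^{2/3}$ integer points for infinitely many dilations $R$, and Petrov [P] proved that it cannot.

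Two questions remain. Is there a universal curve for van der Corput's remainder itself? And what is the true order of the remainder when the curve is smoother?

For points *on* a curve, smoothness was exploited by Swinnerton-Dyer [SD] and by Bombieri and Pila [BP]. Chen, Xi and Yang [CXY] recently obtained the sharp exponent $1/2$ for $C^4$ curves and the exponent $4/7$ for $C^3$ curves.

For the remainder, Iwaniec and Mozzochi [IM] obtained the exponent $7/11$ for the disc by the method of [BI], and Huxley [H2] reached $131/208$ for $C^3$ curves. For the disc this was improved by Li and Yang [LY], and Cen, Gao, Zhang and Zhang [CGZZ] have now passed below $5/8$. None of these exponents is known to be attained. I know of no smoothness class above $C^2$ for which the true exponent had been found.

Here we find the exact order of the remainder in a whole interval of classes.

| Boundary | Remainder for every body | Attained infinitely often by one body |
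|---|---|---|
| curvature bounded below | $o(R^{2/3})$ | $R^{2/3-\varepsilon}$, for any given $\varepsilon>0$ |
| $C^s$, $2<s<5/2$, positive curvature | $O(R^{s/(2s-1)})$ | $cR^{s/(2s-1)}$ |
| $C^{5/2}$, positive curvature | $O(R^{5/8}(\log R)^{1/4})$ | $cR^{5/8}$ |

Thus van der Corput's class has no universal curve, while every class $C^s$ with $2<s<5/2$ has one. Nothing new is claimed for the disc.

The upper bounds follow the two-spacing scheme of [BI], [IM] and [H1]. In particular, Lemma 3 adapts the matrix argument of those works to Hölder curvature. The one deep result that we use without proof is the amplitude dependent wave envelope estimate of Guth and Maldague [GM], which refines [GWZ]. Cone estimates entered this subject in [BW] and [LY], and level sets replace moments in related recent work [W]. We apply [GM] directly to narrow sectors of the dual lattice. This needs only a quadratic approximation of the curve.

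## § 1. Definitions and notation

**1.** We write $e(x)=e^{2\pi ix}$ and denote Lebesgue measure by $|X|$. For a plane set $X$ and a convex body $\Omega$, put
$$P(X)=\#(X\cap\mathbb Z^2)-|X|,\qquad \widehat 1_X(\xi)=\int_Xe(x\cdot\xi)\,dx,\qquad E(R)=\sup_{z\in\mathbb R^2}|P(R\Omega+z)|.$$

**2.** Let $h(\xi)=\max_{x\in\Omega}x\cdot\xi$ be the support function, and write $h(\varphi)=h(\cos\varphi,\sin\varphi)$. The radius of curvature is $\rho=h+h''$.

The class $\mathcal K$ consists of the bodies for which $\rho$ is a bounded measurable function. This is what "curvature bounded below" means, and corners are allowed. For non-integer $s>2$, the class $\mathcal K^s$ consists of the bodies with $\rho>0$ and $h$ in the Hölder class $C^s$. Equivalently, the boundary is $C^s$ and has positive curvature.

Put $F(t)=h(1,t)$ and $\tilde\rho(t)=\rho(\arctan t)$. Then $F''(t)=\tilde\rho(t)(1+t^2)^{-3/2}$.

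**3.** For $\xi=r(\cos\varphi,\sin\varphi)$ with $r>0$, define the *amplitude*
$$A(\xi)=\frac1{4\pi^2\sqrt r}\int_{-\pi/2}^{\pi/2}\frac{e(-rv(\psi))-1}{\sin^2\psi}\,d\psi,\qquad v(\psi)=\int_0^\psi\rho(\varphi+t)\sin t\,dt .$$

**4.** For $R,H\ge1$ put
$$\Sigma(R,H)=H^{-2}\sup\Big|\sum_{\xi\in\mathbb Z^2}g(\xi/H)A(R\xi)\,e\big(Rh(\xi)+z\cdot\xi\big)\Big|.\tag{1}$$
The supremum is over $z\in\mathbb R^2$, over the four rotations of $\Omega$ by multiples of $\pi/2$, and over functions $g$ with $\|g\|_{C^2}\le1$ supported in $\{1/2\le\xi_1\le2,\ |\xi_2|\le2\xi_1\}$.

**5.** Let $\Phi(u)=u_2^2/u_1$ and $D=[1/16,16]\times[-16,16]$. For a lattice $\Lambda\subset\mathbb R^2$ put
$$M_\Lambda(c)=\max_{x\in\mathbb R^2}\Big|\sum_{u\in\Lambda\cap D}e\big(x\cdot u+c\,\Phi(u)\big)\Big|.$$
For $n,B\ge1$, we call $\Lambda$ an *$(n,B)$-lattice* if it has covolume $1/n$ and all its nonzero vectors have length at least $n^{-1/2}B^{-1}$. For example,
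$$\Lambda_n(y,\beta)=n^{-1/2}\{(y(a+\beta b),\ b/y):a,b\in\mathbb Z\}$$
is an $(n,B)$-lattice with $B=\max(y,1/y)$.

**6.** Let $0<\ell\le1/4$ and $Q=\ell^{-1/2}$. An *index* is an integer $j$ with $|j\ell|\le5/2$. Let $t_j=p_j/q_j$ be a fraction of least positive denominator in $[j\ell,(j+1)\ell)$. Choose integers $p_j',q_j'$ with $q_jp_j'-p_jq_j'=1$ and $|q_j'|\le q_j/2$, and put
$$y_j=q_j/Q,\qquad \beta_j=q_j'/q_j .$$
For $Y\in2^{\mathbb Z}$, let $J_Y$ be the set of indices with $Y\le y_j<2Y$, and let $B_Y=\max(Y,1/Y)$.

**7.** Given $0<\alpha\le1/2$, put $L=1$ if $\alpha<1/2$, and $L=\log(2/\ell)$ if $\alpha=1/2$.

## § 2. Preliminary statements

Poisson summation reduces the remainder to the sums (1). We cut the frequencies into sectors so narrow that the curve may be replaced by a parabola in each of them. When a sector holds only $O(1)$ frequencies, a suitable curve prevents cancellation, as we shall see in § 4. When it holds about $n$ frequencies, we gain almost a factor $n^{1/3}$ on average. Lemma 2 shows that few parabolas give a large sum, and Lemma 3 shows that our curve cannot use the same parabola too often.

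We begin with a form of stationary phase that needs no smoothness. Put
$$a_0=\frac1{4\pi^2}\int_{\mathbb R}\frac{e(-w^2/2)-1}{w^2}\,dw.$$
The real part of $a_0$ is negative, so $a_0\neq0$.

**Lemma 1.** *Let $\rho\le K$. The following hold with constants depending only on $K$.*

*1°. We have $A(\xi)\ll1$ and*
$$\widehat1_\Omega(\xi)=|\xi|^{-3/2}\Big(A(\xi)e(h(\xi))+\overline{A(-\xi)e(h(-\xi))}\Big).$$

*2°. Let $\xi=r(\cos\varphi,\sin\varphi)$, $\rho_0\in[0,K]$ and $2\le N\le r^{1/4}$. Then*
$$A(\xi)=a_0\rho_0^{1/2}+O(N^{-1}+N^2\Delta),\qquad \Delta=\frac{\sqrt r}N\int_{|\psi|\le N/\sqrt r}|\rho(\varphi+\psi)-\rho_0|\,d\psi .$$

**Proof.** Parametrize the boundary by the angle $\varphi+\psi$ of the outer normal. The length element is $\rho\,d\psi$, and $x\cdot\xi=h(\xi)-rv(\psi)$. By the divergence theorem,
$$\widehat1_\Omega(\xi)=\frac{e(h(\xi))}{2\pi ir}\int_{-\pi}^{\pi}e(-rv(\psi))\,\rho(\varphi+\psi)\cos\psi\,d\psi .$$
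On $|\psi|\le\pi/2$, write the integrand as $(-2\pi ir)^{-1}\cot\psi\;d\big(e(-rv)-1\big)$ and integrate by parts. There are no boundary terms, since $v=O(\psi^2)$ and $\cot(\pm\pi/2)=0$. This gives the first term in 1°. The other half of the boundary gives the conjugate of the same term for $-\xi$.

The substitution $\psi=w/\sqrt r$ gives
$$4\pi^2A(\xi)=\int_{|w|\le\pi\sqrt r/2}\frac{e(-rv(w/\sqrt r))-1}{r\sin^2(w/\sqrt r)}\,dw,$$
which we compare with
$$4\pi^2a_0\rho_0^{1/2}=\int_{\mathbb R}\frac{e(-\rho_0w^2/2)-1}{w^2}\,dw .$$
Both integrands are $O(\min(1,w^{-2}))$. Hence $A\ll1$, and the ranges $|w|\le1/N$ and $|w|\ge N$ contribute $O(1/N)$. In the remaining range,
$$rv(w/\sqrt r)=\frac{\rho_0w^2}2+O\Big(|w|N\Delta+\frac{w^4}r\Big),\qquad \frac1{r\sin^2(w/\sqrt r)}=\frac1{w^2}+O\Big(\frac1r\Big).$$
So the integrals over that range differ by $O(N\Delta\log N+N^3/r)$. This proves 2°. ∎

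**Corollary.** *If $\Omega\in\mathcal K$, then $\Sigma(R,H)\ll1$. Moreover, for $R\ge2$, $0<\delta\le1$ and any $m\ge1$,*
$$E(R)\ll_{\Omega,m} R\delta+\max_\pm\sum_{H=1,2,4,\dots}(RH)^{1/2}(1+\delta H)^{-m}\,\Sigma(R\pm\delta,H).\tag{2}$$

**Proof.** The first statement follows from $A\ll1$.

For the second, we may translate $\Omega$ so that it contains a disc centred at the origin. Let $\mu\ge0$ be a smooth radial function of integral $1$ supported in this disc, and put $\mu_\delta(x)=\delta^{-2}\mu(x/\delta)$. Then
$$1_{(R-\delta)\Omega}*\mu_\delta\le1_{R\Omega}\le1_{(R+\delta)\Omega}*\mu_\delta .$$
Sum over a translate of $\mathbb Z^2$ and apply Poisson summation to the two outer functions. The zero frequency gives $R^2|\Omega|+O(R\delta)$.

For the other frequencies use Lemma 1. Its two terms give conjugate sums. Split the first sum by a smooth partition of unity into four angular parts, and then dyadically. After a rotation, each piece is $(R\pm\delta)^{1/2}H^{-3/2}$ times a sum as in (1), with
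$$g(u)=g_0(u)|u|^{-3/2}\widehat\mu(\delta Hu)$$
for a fixed cutoff $g_0$. Finally, $\|g\|_{C^2}\ll_m(1+\delta H)^{-m}$. ∎

If $\Lambda$ is an $(n,B)$-lattice and $X$ is a convex set of diameter $O(1)$, then
$$\#(\Lambda\cap X)\ll n|X|+n^{1/2}B .\tag{3}$$
Indeed, the second term covers the case of collinear points, and otherwise Pick's formula gives the first term.

**Lemma 2.** *Let $\Lambda$ be an $(n,B)$-lattice with $B\le n^{1/6}$. For every interval $I$ of length $n^{4/3}$ and every $\varepsilon>0$,*
$$\sum_{c\in I\cap\mathbb Z}M_\Lambda(c)^4\ll_\varepsilon n^{4+\varepsilon}B^2 .$$

We prove this in the appendix. For bounded $B$, it says that $M_\Lambda(c)$ is $O(n^{2/3+\varepsilon})$ on average, whereas the trivial bound is $O(n)$.

**Lemma 3.** *1°. We have $y_j^2|\beta_j|\le2$ and $\#J_Y\ll Q^2B_Y^{-2}$.*

*2°. Let $0<\alpha\le1/2$, $1\le\lambda\le Q$ and $J\subset J_Y$. Suppose that numbers $\kappa_j\in[1/K,K]$, $j\in J$, satisfy*
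$$|\kappa_j-\kappa_{j'}|\le K\lambda^{-1}|j-j'|^\alpha .\tag{4}$$
*Put*
$$c_j=\lambda\kappa_j(Y/y_j)^3,\qquad d_j=\lambda Y^2\beta_j .$$
*Then the number of pairs $(i,j)\in J^2$ with $|c_i-c_j|\le1$ and $|d_i-d_j|\le1$ is $O_{K,\alpha}(Q^4\lambda^{-2}L)$.*

**Proof.** 1°. We drop the subscript $j$. If $q=1$, then $q'=0$. If $q\ge2$, the two neighbours of $p/q$ in the Farey sequence of order $q$ have denominators $q_\pm<q$. These satisfy $q_-+q_+=q$ and $|q'|=\min(q_-,q_+)$. By the minimality of $q$, both neighbours lie outside our interval, so their distance $1/(q_-q_+)$ is at least $\ell$. Thus $q|q'|\le2q_-q_+\le2Q^2$, which is the first assertion.

For $Y\le1$, there are $O(Y^2Q^2)$ fractions in $[-3,3]$ with denominator less than $2YQ$.

For $Y\ge2$, we have
$$1\le|q'|\le\frac{2Q}Y,\qquad \Big|\frac pq-\frac{p'}{q'}\Big|\le\frac1{YQ|q'|}.$$
Each $q'$ allows $O(|q'|)$ values of $p'$, and each pair $(p',q')$ allows $O(Q/(Y|q'|))$ indices. The total is $O(Q^2/Y^2)$.

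2°. Put $X=Q^2/\lambda$ and $\gamma_j=\begin{pmatrix}q_j&q_j'\\p_j&p_j'\end{pmatrix}$. To each pair under consideration attach the matrix
$$\gamma_i\gamma_j^{-1}=\begin{pmatrix}a&k\\ b&a'\end{pmatrix}\in SL_2(\mathbb Z).$$
Direct multiplication gives
$$k=q_iq_j(\beta_i-\beta_j),\qquad a+kt_j=\frac{q_i}{q_j},\qquad a'-kt_i=\frac{q_j}{q_i},\qquad t_i=\frac{b+a't_j}{a+kt_j}.\tag{5}$$
Here $1/2<q_i/q_j<2$. The matrix and $j$ together determine $i$. The conditions on $d_i-d_j$ and on $c_i-c_j$ imply, respectively,
$$|k|\le4X,\qquad a+kt_j=(\kappa_i/\kappa_j)^{1/3}+O(1/\lambda).\tag{6}$$

If $k=0$, then $a=a'=1$ and $b=O(1)$. These matrices give $O(Q^2)$ pairs, and $Q^2\le X^2$.

Now fix $k\ne0$. By (5), $a$ and $a'$ are $O(|k|)$, and $aa'\equiv1\pmod k$. So there are $O(|k|)$ possible matrices.

Let $(i,j)$ and $(i',j')$ have the same matrix, and suppose that $m=|j-j'|\ge2$. Then $|t_j-t_{j'}|\asymp m\ell$. By (5) we have $|t_i-t_{i'}|\le4|t_j-t_{j'}|$, so $|i-i'|\ll m$. Subtracting the two relations (6) and using (4), we get
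$$|k|\,m\ell\ll\lambda^{-1}m^\alpha .$$
Thus each matrix gives $O\big((X/|k|)^{1/(1-\alpha)}\big)$ pairs. It remains to note that
$$\sum_{1\le k\le4X}k\,(X/k)^{1/(1-\alpha)}\ll X^2L.\qquad∎$$

## § 3. Main part

**Theorem 1.** *Let $\Omega\in\mathcal K^s$ and $R\ge2$. If $2<s<5/2$, then*
$$E(R)\ll_{\Omega,s} R^{s/(2s-1)} .$$
*If $s=5/2$, then $E(R)\ll_\Omega R^{5/8}(\log R)^{1/4}$.*

**Theorem 2.** *For every $\Omega\in\mathcal K$ we have $E(R)=o(R^{2/3})$ as $R\to\infty$.*

Fix a smooth $\chi\ge0$ supported in $[-1,1]$ with $\sum_j\chi(x-j)=1$. For a given $\ell$, the sum in (1) equals $\sum_jZ_j$, where $j$ runs over the indices and
$$Z_j=\sum_\xi\chi\Big(\frac{\xi_2}{\ell\xi_1}-j\Big)g(\xi/H)A(R\xi)\,e\big(Rh(\xi)+z\cdot\xi\big).$$

**Lemma 4.** *Let $K\ge1$, $\rho\le K$, $0<\alpha\le1/2$ and $\varepsilon>0$. Put $n=H^2\ell$ and $\lambda=RH\ell^2$, and suppose that*
$$1\le n^{4/3}\le\lambda\le\ell^{-\alpha}.\tag{7}$$
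*For a set $J$ of indices put $Z(J)=H^{-2}\sum_{j\in J}|Z_j|$. The following hold with constants depending only on $K,\alpha,\varepsilon$.*

*1°. We always have $Z(J)\ll\ell\,\#J+n^{-1/2}$.*

*2°. Suppose that numbers $\rho_j\in[0,K]$, $j\in J$, satisfy*
$$\int_{|t-j\ell|\le2\ell}|\tilde\rho(t)-\rho_j|^2\,dt\le K\ell\lambda^{-2}.\tag{8}$$
*Then $Z(J)\ll\max_{j\in J}\rho_j^{1/2}+n^{-1/3}$.*

*3°. Suppose in addition that $\rho_j\ge1/K$ and*
$$|\rho_j-\rho_{j'}|\le K\lambda^{-1}|j-j'|^\alpha\qquad(j,j'\in J).\tag{9}$$
*Then $Z(J)\ll n^{-1/3+\varepsilon}L^{1/4}$.*

We first deduce the theorems from this lemma. When estimating $\Sigma(R\pm\delta,H)$, we write $R$ in place of $R\pm\delta$.

**Proof of Theorem 1.** Put $\alpha=s-2$, $\vartheta=s/(2s-1)$, and
$$\delta=R^{\vartheta-1},\qquad H_0=R^{2\vartheta-1},\qquad H_1=R^{(3s-2)/(5s+2)}.$$
In (2), the term $R\delta$ and the terms with $H\le H_0$ contribute $O(R^\vartheta)$.

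Next,
$$\frac{3s-2}{5s+2}-(1-\vartheta)=\frac{(s-2)^2}{(5s+2)(2s-1)}>0 .$$
So $\delta H_1$ is a positive power of $R$, and the terms with $H>H_1$ are negligible when $m$ is large.

For $H_0<H\le H_1$, take $\ell=(RH)^{-1/s}$. Then
$$\lambda=\ell^{-\alpha},\qquad n=(H/H_0)^{1/\vartheta}\ge1 ,$$
and the inequality $n^{4/3}\le\lambda$ is equivalent to $H\le H_1$. Thus (7) holds. Since $\tilde\rho$ is $\alpha$-Hölder, (8) and (9) hold for all indices with $\rho_j=\tilde\rho(j\ell)$ and a constant $K$ depending on $\Omega$. By part 3° of Lemma 4,
$$(RH)^{1/2}\,\Sigma(R,H)\ll R^\vartheta\, n^{\vartheta/2-1/3+\varepsilon}L^{1/4}.$$
As $\vartheta<2/3$, the exponent of $n$ is negative for small $\varepsilon$. The sum over dyadic $H>H_0$ is therefore dominated by a convergent geometric series. Finally, $L=1$ for $s<5/2$, and $L\ll\log R$ for $s=5/2$. ∎

**Proof of Theorem 2.** Fix a small $\eta>0$ and apply (2) with $\delta=\eta R^{-1/3}$ and $m=1$. The term $R\delta$ and the terms outside the range
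$$\eta^2R^{1/3}\le H\le\eta^{-4}R^{1/3}$$
contribute $O(\eta R^{2/3})$. Only $O_\eta(1)$ terms remain. So it is enough to show that $\Sigma(R,H)\to0$ uniformly in this range. We treat one of the four rotations of $\Omega$.

Fix $\zeta>0$. By the theorems of Lebesgue, Egorov and Lusin, there is a compact set $G\subset[-3,3]$ of measure at least $6-\zeta$ such that $\tilde\rho|_G$ is continuous and
$$\frac1r\int_{|t'-t|\le r}|\tilde\rho(t')-\tilde\rho(t)|^2\,dt'\to0\qquad(r\to0)$$
uniformly for $t\in G$.

Fix $n$ large in terms of $\eta$, and take $\ell=n/H^2$ and $\alpha=1/4$. Then $\lambda=n^2R/H^3$ is at least $n^{4/3}$ and stays bounded as $R\to\infty$, while $\ell\to0$. Hence (7) holds for large $R$.

At most $\zeta/\ell$ of the intervals $[j\ell,(j+1)\ell)$ miss $G$. By part 1° of Lemma 4, they contribute $O(\zeta+n^{-1/2})$.

For every other index, let $\rho_j$ be the value of $\tilde\rho$ at a point of $G$ in its interval. Then (8) holds for large $R$. So does (9): for $|j-j'|\ge\lambda^4$ it follows from the boundedness of $\tilde\rho$, and for $|j-j'|<\lambda^4$ it follows from uniform continuity on $G$.

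By part 2°, the indices with $\rho_j<\zeta$ contribute $O(\zeta^{1/2}+n^{-1/3})$, with a constant independent of $\zeta$. By part 3°, the remaining indices contribute $O_\zeta(n^{-1/4})$. Therefore
$$\limsup_{R\to\infty}\ \sup_H\ \Sigma(R,H)\le O(\zeta^{1/2})+O_\zeta(n^{-1/4}).$$
Let $n\to\infty$ and then $\zeta\to0$. ∎

**Proof of Lemma 4.** Trivially $Z(J)\ll1$. So we may assume that $n$, and hence $\lambda$, is large.

1°. In the $j$-th sector use the coordinates
$$u_1=\frac{\xi_1}H,\qquad u_2=\frac{\xi_2-t_j\xi_1}{H\ell}.$$
Writing $\xi=a(q_j,p_j)+b(q_j',p_j')$, we find $\xi_1=q_j(a+\beta_jb)$ and $\xi_2-t_j\xi_1=b/q_j$. So $\mathbb Z^2$ becomes the lattice $\Lambda_j=\Lambda_n(y_j,\beta_j)$.

The nonzero terms of $Z_j$ have $1/2\le u_1\le2$ and $|u_2|\le4$. By (3),
$$|Z_j|\ll n+n^{1/2}B_Y\qquad(j\in J_Y).\tag{10}$$
Since $H^2=nQ^2$ and $\#J_Y\ll Q^2B_Y^{-2}$, part 1° follows.

2°. For $\xi$ in the $j$-th sector, apply Lemma 1 to $R\xi$ with $N=\lambda^{1/4}$ and $\rho_0=\rho_j$. Here $r\asymp RH=\lambda\ell^{-2}$. The angular window has length $O(\ell\lambda^{-1/4})$, so its slopes lie in the interval of (8). By the Cauchy–Schwarz inequality, $\Delta\ll\lambda^{-3/4}$. Hence
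$$A(R\xi)=a_0\rho_j^{1/2}+O(\lambda^{-1/4})=a_0\rho_j^{1/2}+O(n^{-1/3}).\tag{11}$$
There are $O(H^2)$ terms in all, and part 2° follows.

3°. By (10) and Lemma 3, the classes $J_Y$ with $B_Y>n^{1/6}$ contribute $O(n^{-1/3})$ to $Z(J)$. The error terms in (11) also contribute $O(n^{-1/3})$ in total. Let $S_j$ denote the sum $Z_j$ with the factor $A(R\xi)$ omitted. It is enough to prove that, whenever $B_Y\le n^{1/6}$,
$$\sum_{j\in J\cap J_Y}|S_j|\ll Q^2n^{2/3+\varepsilon}B_Y^{-1/2}L^{1/4},\tag{12}$$
since $\sum_YB_Y^{-1/2}$ converges.

*Replacing the curve by a parabola.* Put $\kappa_j=\frac12\rho_j(1+t_j^2)^{-3/2}$. By (7),
$$|t_j-t_{j'}|\ll(\ell|j-j'|)^\alpha\le\lambda^{-1}|j-j'|^\alpha .$$
So the $\kappa_j$ satisfy the hypotheses of Lemma 3, with a larger $K$. Also $\lambda\le\ell^{-\alpha}\le Q$.

Define $\Psi_j$ by
$$F(t_j+\ell x)=F(t_j)+F'(t_j)\ell x+\kappa_j\ell^2x^2+\ell^2\lambda^{-1}\Psi_j(x)$$
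on the interval where $|t_j+\ell x-j\ell|\le\ell$. We have $\Psi_j(0)=\Psi_j'(0)=0$. By (8) and the inequality $\ell\le1/\lambda$, we have $\|\Psi_j''\|_{L^2}\ll1$. Thus $\Psi_j$ and $\Psi_j'$ are uniformly bounded. Moreover,
$$Rh(\xi)+z\cdot\xi=x_j\cdot u+\lambda\kappa_j\Phi(u)+u_1\Psi_j(u_2/u_1)$$
for some $x_j\in\mathbb R^2$. Absorbing the last term into the weight, we obtain
$$S_j=\sum_{u\in\Lambda_j}W_j(u)\,e\big(x_j\cdot u+\lambda\kappa_j\Phi(u)\big).$$
Here $W_j$ is continuous and supported in $[1/2,2]\times[-4,4]$, and its weak derivatives of order at most $2$ are $O(1)$ in $L^2$.

*Rounding the parameters.* Let $c_j,d_j$ be as in Lemma 3, and let $c,d$ be their integer parts. Both are $O(\lambda)$; for $d$ we use part 1° of that lemma. Put
$$\Lambda^{(d)}=\Lambda_n\Big(Y,\frac d{\lambda Y^2}\Big),\qquad m=\frac{y_j}Y\in[1,2),\qquad \omega=\frac{d_j-d}\lambda\in\Big[0,\frac1\lambda\Big).$$
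The linear map
$$w\mapsto u=\big(m(w_1+\omega w_2),\ w_2/m\big)$$
takes $\Lambda^{(d)}$ onto $\Lambda_j$. The preimage of the support of $W_j$ lies in $D$, and there
$$\lambda\kappa_j\Phi(u)=\frac{c_jw_2^2}{w_1+\omega w_2}.$$
This differs from $c\,\Phi(w)$ by a function whose derivatives of order at most $2$ are $O(1)$. Hence
$$S_j=\sum_{w\in\Lambda^{(d)}\cap D}\widetilde W_j(w)\,e\big(\tilde x_j\cdot w+c\,\Phi(w)\big),$$
where the derivatives of $\widetilde W_j$ of order at most $2$ are again $O(1)$ in $L^2$. In two dimensions, this implies that the Fourier transform of $\widetilde W_j$ is $O(1)$ in $L^1$. By Fourier inversion,
$$|S_j|\ll M_{\Lambda^{(d)}}(c).$$

*Summing over the sectors.* Let $\nu(c,d)$ be the number of $j\in J\cap J_Y$ that give the pair $(c,d)$. By Lemma 3,
$$\sum\nu(c,d)\ll Q^2B_Y^{-2},\qquad\sum\nu(c,d)^2\ll Q^4\lambda^{-2}L .$$
Since $\lambda\ge n^{4/3}$, the range of $c$ is covered by $O(\lambda n^{-4/3})$ intervals of length $n^{4/3}$. There are $O(\lambda)$ values of $d$, and each $\Lambda^{(d)}$ is an $(n,B_Y)$-lattice. So Lemma 2 gives
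$$\sum_{c,d}M_{\Lambda^{(d)}}(c)^4\ll\lambda^2n^{8/3+\varepsilon}B_Y^2 .$$
Now (12) follows from Hölder's inequality in the form
$$\sum\nu M\le\Big(\sum\nu\Big)^{1/2}\Big(\sum\nu^2\Big)^{1/4}\Big(\sum M^4\Big)^{1/4}.\qquad∎$$

**Note.** Shrinking $R\Omega$ slightly about an interior point removes exactly the integer points of its boundary. So Theorem 2 contains the theorem of [P] for curves with curvature bounded below.

## § 4. How large the remainder can be

We now show that Theorem 1 gives the true order. We modify many short arcs independently, as Schmidt [S] did for the discrepancy of convex sets. The effect of each modification is measured by a Fourier coefficient, in the spirit of Beck [B]. See also [D] for discrepancy with respect to smooth convex sets.

**Theorem 3.** *For every non-integer $s>2$ there are $\Omega\in\mathcal K^s$ and $c>0$ such that*
$$|P(R\Omega)|\ge cR^{s/(2s-1)}$$
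*for infinitely many positive integers $R$.*

**Proof.** We first describe one step of the construction. Let $\Omega$ be a $C^\infty$ body with $1/2<\rho<2$, and let $R$ be a large integer. Define $H$ and $\ell$ by
$$\ell=\frac1{8H^2},\qquad RH\ell^s=1 .$$
Then $(RH)^{1/2}\asymp R^{s/(2s-1)}$.

There are $\gg H^2$ primitive integer vectors $\xi^{(j)}$ in the first quadrant with $H\le|\xi^{(j)}|\le2H$. Their angles $\varphi_j$ are $2\ell$-separated. Fix a smooth function $b$ supported in $(-1,1)$ with $b(0)=1$, and put
$$b_j(\varphi)=\frac1{2R|\xi^{(j)}|}\,b\Big(\frac{\varphi-\varphi_j}\ell\Big),\qquad b_I=\sum_{j\in I}b_j .$$
The supports are disjoint, so for every set $I$,
$$\|b_I\|_{C^m}\ll_m\ell^{s-m}.\tag{13}$$
Since $s>2$, for large $R$ the function $h+b_I$ is the support function of a body $\Omega_I$. Its radius of curvature is $\rho+O(\ell^{s-2})$. Write $\Omega_j=\Omega_{\{j\}}$.

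The boundary point with a given normal depends only on the support function and its derivative at that normal. So the modifications replace disjoint arcs of the boundary. Away from the boundaries we therefore have
$$1_{\Omega_I}-1_\Omega=\sum_{j\in I}(1_{\Omega_j}-1_\Omega).\tag{14}$$

Passing from $\Omega$ to $\Omega_j$ increases $h(R\xi^{(j)})$ by exactly $1/2$ and leaves $h(-R\xi^{(j)})$ unchanged. Apply Lemma 1 with $N$ tending to infinity slowly. Uniformly in $j$, we get
$$\widehat1_{R\Omega_j}(\xi^{(j)})-\widehat1_{R\Omega}(\xi^{(j)})=R^{1/2}|\xi^{(j)}|^{-3/2}\Big(-2a_0\rho(\varphi_j)^{1/2}e\big(Rh(\xi^{(j)})\big)+o(1)\Big).$$
The left side is a Fourier coefficient of the periodic function
$$D_j(z)=P(R\Omega_j+z)-P(R\Omega+z).$$
Hence $\int_{[0,1]^2}|D_j|\gg R^{1/2}H^{-3/2}$. Summing over $j$, we find $z\in[0,1]^2$ such that
$$\sum_j|D_j(z)|\gg(RH)^{1/2}.$$
By avoiding a null set, we may also assume that no boundary $\partial(R\Omega_I+z)$ contains an integer point.

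Let $I_\pm=\{j:\pm D_j(z)>0\}$. By (14),
$$P(R\Omega_{I_+}+z)-P(R\Omega_{I_-}+z)=\sum_j|D_j(z)|.$$
So one of the bodies $\Omega'=\Omega_{I_\pm}+z/R$ satisfies
$$|P(R\Omega')|\ge2cR^{s/(2s-1)},$$
with $c>0$ depending only on $s$. The boundary of $R\Omega'$ contains no integer points. Therefore the same inequality, with $c$ in place of $2c$, holds for all bodies whose support functions are uniformly close enough to that of $\Omega'$.

Now start from the unit disc and repeat this step with integers $R_k\ge2^k$. Let them grow so fast that $\ell_{k+1}\le\ell_k/2$, that the total change of $\rho$ is less than $1/2$, and that all earlier inequalities persist in the limit.

The translations converge, and they add only a linear function to $h$. Put $m=\lfloor s\rfloor$. By (13), the $m$-th derivative of the sum of all the bumps changes, over a distance $x$, by
$$\ll\sum_k\min\big(\ell_k^{s-m},\ x\,\ell_k^{s-m-1}\big)\ll x^{s-m}.$$
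Thus the limit body belongs to $\mathcal K^s$. ∎

**Note.** By Theorem 3, the bound $O(R^{1/2+\varepsilon})$ conjectured for the disc fails in every class of finite smoothness. For $C^3$ curves, no exponent below $3/5$ is possible. I have not determined the true exponent for $s>5/2$. The proof of Theorem 1 stops there because Lemma 3 needs $\alpha\le1/2$ and $\lambda\le Q$.

## Appendix. Large values of exponential sums on a cone

We first state the theorem of Guth and Maldague. Let
$$\Gamma=\{\omega\in\mathbb R^3:\ \omega_1^2+\omega_2^2=\omega_3^2,\ \ 1/2\le\omega_3\le1\},$$
and let $T$ be large. Cut the $T^{-1}$-neighbourhood of $\Gamma$ into the standard planks $\theta$ of angular width $\asymp T^{-1/2}$. Let $f_\theta$ denote the Fourier restriction of $f$ to $\theta$.

For each dyadic $\sigma\in[T^{-1/2},1]$, group the planks into $O(1/\sigma)$ sectors $\tau$ of angular width $\asymp\sigma$, and put
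$$G_\tau=\sum_{\theta\subset\tau}|f_\theta|^2 .$$
Each $\tau$ comes with a tiling of $\mathbb R^3$ by its wave envelopes $U$, which are boxes of size $\sigma^2T\times\sigma T\times T$, and with weights $W_U\ge0$ adapted to them. We shall use only the properties $\int W_U\ll|U|$ and $\sum_UW_U\ll1$. Write $\langle G\rangle_U=|U|^{-1}\int GW_U$.

**Theorem** ([GM, Theorem 2]). *Let $f$ be a Schwartz function whose Fourier transform is supported in the $T^{-1}$-neighbourhood of $\Gamma$. For all $V,\varepsilon>0$,*
$$V^4\,|\{|f|>V\}|\le C_\varepsilon T^\varepsilon\sum_\sigma\sum_\tau{\sum_U}'\,|U|\,\langle G_\tau\rangle_U^2,\tag{a1}$$
*where the last sum runs only over those $U$ for which*
$$\langle G_\tau\rangle_U\ge C_\varepsilon^{-1}T^{-\varepsilon}\sigma^2V^2.\tag{a2}$$

In [GM] the threshold contains $(\#\tau)^{-2}$ in place of $\sigma^2$, where $\#\tau$ counts the sectors with $f_\tau\not\equiv0$. Our form follows because $\#\tau\ll1/\sigma$. We also note that, by the Cauchy–Schwarz inequality, any function $G$ satisfies
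$$\sum_U|U|\,|\langle G\rangle_U|^2\ll\|G\|_2^2.\tag{a3}$$

**Proof of Lemma 2.** We may assume that $n$ is large. Put $T=n^{4/3}$.

*Elementary counts.* For $0\ne v\in\Lambda$, let $v_0$ be the primitive vector with $v=kv_0$, $k\ge1$. All vectors below have length $O(1)$, so each $v_0$ has $O(1/|v_0|)$ relevant multiples.

There are $O(1+nr^2)$ primitive vectors of length at most $r$. Indeed, either there are at most two of them, or they are not collinear with the origin and Pick's formula applies. Summing over dyadic $r\gg n^{-1/2}B^{-1}$, we get
$$\sum_{v_0}|v_0|^{-2}\ll nB^2\log n,\qquad\sum_{v_0}|v_0|^{-3}\ll n^{3/2}B^3\le n^{5/3}B^2.\tag{a4}$$
The first bound also holds for $\sum_{v\neq0}|v|^{-2}$, since $\sum k^{-2}$ converges.

For $u\in\Lambda$, the determinant $\det(u,v)$ is a multiple of $k/n$. Each of its values defines a line containing $O(1/|v_0|)$ points of $\Lambda\cap D$. Hence
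$$\#\{u\in\Lambda\cap D:\ |\det(u,v)|\le\sigma\}\ll\frac{n\sigma}{|v|}+\frac1{|v_0|}.\tag{a5}$$

*Passing to the cone.* After an integer shift of $c$, we may assume that the integers of $I$ lie in $[0,T]$. This introduces coefficients $a_u$ with $|a_u|=1$.

Split $\Lambda\cap D$ into $O(1)$ parts, on each of which $m/2\le u_1+\Phi(u)\le m$ for some $m\asymp1$. It is enough to treat one part $\Pi$. Let $M(c)$ be the corresponding maximum over $x$. By (3), $\#\Pi\ll n$.

Put $\omega_u=(u_1,u_2,\Phi(u))$. The linear map
$$\omega\mapsto m^{-1}(\omega_1-\omega_3,\ 2\omega_2,\ \omega_1+\omega_3)$$
takes $\omega_u$ to a point of $\Gamma$ with angular coordinate $2\arctan(u_2/u_1)$. We transport (a1) by this map, which affects only the constants.

Fix a Schwartz function $\eta$ with $|\eta|\ge1$ on $[-1,1]^3$ and with Fourier support in a sufficiently small ball about the origin. Then (a1) applies to
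$$f(X)=\eta(X/T)\sum_{u\in\Pi}a_u\,e(X\cdot\omega_u),\qquad X=(x,c)\in\mathbb R^3 .$$
We have
$$f_\theta(X)=\sum_{u\in\Pi_\theta}a_u\,\eta_{u,\theta}(X)\,e(X\cdot\omega_u),$$
where $\Pi_\theta$ consists of those $u$ whose term has Fourier support meeting $\theta$. Each $u$ belongs to $O(1)$ of the sets $\Pi_\theta$.

The Fourier transform of $\eta_{u,\theta}$ is a restriction of that of $\eta(\cdot/T)$. So it is supported in a ball of radius $O(1/T)$ about the origin, and
$$\|\eta_{u,\theta}\|_\infty\ll1,\qquad\|\eta_{u,\theta}\|_2^2\ll T^3 .$$

Fix $\sigma$. Expand the squares and write $G_\tau=G_\tau^0+G_\tau^1$. Here $G_\tau^0$ contains the terms with $u=u'$, and $G_\tau^1$ contains those with $u\ne u'$.

*Off-diagonal terms.* For $v\neq0$, let $r_\tau(v)$ count the triples $(\theta,u,u')$ with $\theta\subset\tau$, $u,u'\in\Pi_\theta$ and $u-u'=v$.

Distinct vectors $v$ are at least $n^{-2/3}$ apart, which is much more than $1/T$. So terms with different $v$ are orthogonal, and
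$$\|G_\tau^1\|_2^2\ll T^3\sum_vr_\tau(v)^2.$$
Every such triple has $|\det(u,v)|=|\det(u,u')|\ll T^{-1/2}$. Thus (a5) bounds $\sum_\tau r_\tau(v)$, and (a4) gives
$$\sum_\tau\|G_\tau^1\|_2^2\ll T^3\sum_{v\ne0}\Big(\frac{n}{T^{1/2}|v|}+\frac1{|v_0|}\Big)^2\ll T^3n^{5/3}B^2\log n.\tag{a6}$$

*Diagonal terms.* Put $N_\tau=\sum_{\theta\subset\tau}\#\Pi_\theta$. By (3),
$$\|G_\tau^0\|_\infty\ll N_\tau\ll n\sigma+n^{2/3}.\tag{a7}$$
Up to a constant, $\sum_\tau N_\tau^2$ is at most the number of pairs $u,u'\in\Pi$ with $|\det(u,u')|\ll\sigma$. Apply (a5) with $v=u'$, and then (a4). This gives
$$\sum_\tau\|G_\tau^0\|_2^2\ll T^3\sum_\tau N_\tau^2\ll T^3\big(n^2\sigma+nB^2\log n\big).\tag{a8}$$

*Level sets.* Let $V\ge n^{2/3}$ and put $\sigma_0=T^{2\varepsilon}n^{-1/3}$. We estimate the sum over $\tau$ and $U$ in (a1) at each scale $\sigma$.

If $\sigma\le\sigma_0$, then (a3), (a6) and (a8) bound it by $O(T^{3+2\varepsilon}n^{5/3}B^2)$.

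If $\sigma>\sigma_0$, then (a7) gives
$$\langle G_\tau^0\rangle_U\ll n\sigma\le T^{-2\varepsilon}\sigma^2V^2 .$$
For large $n$, every $U$ satisfying (a2) therefore has $\langle G_\tau\rangle_U\le2|\langle G_\tau^1\rangle_U|$. So (a3) and (a6) give the same bound at this scale.

There are $O(\log n)$ scales $\sigma$. Since $f\ll n$, there are also only $O(\log n)$ relevant dyadic levels $V$. Consequently,
$$\int_{|f|>n^{2/3}}|f|^4\ll T^{3+4\varepsilon}n^{5/3}B^2.\tag{a9}$$

*Sampling.* The Fourier support of $f$ lies in a fixed ball, so $f=f*\psi$ for a fixed Schwartz function $\psi$. Split the convolution according to whether $|f|\le n^{2/3}$, and apply Hölder's inequality. For every finite $1$-separated set $\mathcal X\subset\mathbb R^3$, we obtain
$$\sum_{X\in\mathcal X}|f(X)|^4\ll n^{8/3}\,\#\mathcal X+\int_{|f|>n^{2/3}}|f|^4.\tag{a10}$$

For each integer $c\in[0,T]$, the maximum $M(c)$ is attained on a coset of the dual lattice $\Lambda^*$. This lattice is a rotation of $n\Lambda$. So it has covolume $n$, it is $1$-separated, and its covering radius is $O(n^{1/2}B)=o(T)$. The coset therefore has $\asymp T^2/n$ points $x$ in $[-T,T]^2$.

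Let $\mathcal X$ consist of all the resulting points $(x,c)$. By (a9) and (a10),
$$\frac{T^2}n\sum_cM(c)^4\ll T^{3+4\varepsilon}n^{5/3}B^2 .$$
Since $T=n^{4/3}$ and $\varepsilon$ is arbitrary, the lemma follows. ∎
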